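\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\na}{\nabla}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Sharp curvature estimates for 4D expanding Ricci solitons]
{Sharp curvature estimates for four-dimensional gradient expanding Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $4$-dimensional complete gradient expanding Ricci soliton with
nonnegative Ricci curvature satisfies $|Rm|\le CR$, where $C$ depends only on an upper bound
for the scalar curvature $R$. Cao and Liu had obtained this inequality when $R$ has at most
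polynomial decay, with a constant depending on the soliton. We also prove optimal bounds for
all covariant derivatives of $Rm$, a uniform volume lower bound, and the sharp asymptotic
inequality $\limsup |Rm|/R\le\sqrt3$. In every dimension $n\ge5$ we construct an expanding
soliton with positive Ricci curvature on which $|Rm|/R$ is unbounded.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{gradient expanding Ricci soliton}, or \emph{expander}, is a triple $(M^n,g,f)$
consisting of a complete Riemannian manifold and a smooth potential function such that
\begin{equation}\label{sol}
Rc+\na^2f=-\tfrac12 g .
\end{equation}
Steady and shrinking solitons are defined in the same way, with $0$ and $\frac12g$ on the
right. We normalize $f$ by $R+|\na f|^2=-f$, where $R$ is the scalar curvature, and we use
the norm $|Rm|^2=\sum R_{ijkl}^2$.

Expanders give self-similar Ricci flows for all positive time, and they model the way in
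which the flow smooths out a cone. The flat example is the Gaussian expander on $\RR^n$.
Positively curved symmetric examples were found by Bryant \cite{Bryant} and Cao \cite{Cao97}.
Large families with prescribed asymptotic cones are due to Schulze-Simon \cite{SS}, Deruelle
\cite{Der16} and Bamler-Chen \cite{BC}. An expander with $Rc\ge0$ is diffeomorphic to
$\RR^n$, its scalar curvature attains a maximum, and by a theorem of Hamilton it has
Euclidean volume growth (see \cite{CarNi}).

In dimension four, one expects the scalar curvature of a soliton to control the whole
curvature tensor. Munteanu and Wang \cite{MW} proved $|Rm|\le CR$ for shrinking solitons with
bounded $R$; see \cite{Cao22} for a survey of later work. Chan \cite{Chan} showed that a
$4$-dimensional expander with bounded $R$ and proper $f$ has bounded curvature. Assuming
$Rc\ge0$, Cao and Liu \cite{CL} then proved
\begin{equation}\label{CLest}
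|Rm|\le \frac{C}{1-a}R^a,\qquad |\na Rm|\le\frac{C}{(1-a)^2}R^a\qquad(0\le a<1),
\end{equation}
where $C$ depends on $\max R$ and on the geometry of a compact region. They reached
$|Rm|\le CR$ under the further hypothesis that $R$ has at most polynomial decay. Chan and Lee
\cite{ChanLee} showed that this hypothesis can fail, even when the curvature operator is
positive. Other results need assumptions at infinity. Cao-Liu-Xie \cite{CLX} and Chan-Hsiao
\cite{CH} estimate the decay of $Rm$ when $Rc$ decays quadratically. Cao and Xie \cite{CX}
bound $|Rm|/R$ on $4$-dimensional expanders that have nonnegative isotropic curvature and are
asymptotic to a cone of positive scalar curvature.

Our main result gives the linear estimate with no assumption beyond $Rc\ge 0$.

\begin{theorem}\label{main}
Let $(M^4,g,f)$ be a non-flat complete gradient expanding Ricci soliton with $Rc\ge0$. Put
$R_0=\max_MR$ and let $\Lambda\ge R_0$.
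\begin{itemize}
\item[(a)] There is a constant $C$, depending only on $\Lambda$, such that
\[ |Rm|\le CR\quad\text{on } M. \]
On the set $\{-f\ge 2R_0+1\}$ this holds with a universal constant.
\item[(b)] For each $k\ge1$ there is $C_k$, depending only on $k$ and $\Lambda$, such that
\[ |\na^kRm|\le C_kR\Big(1+\ln\frac{R_0}{R}\Big)^{k/2}\quad\text{on } M. \]
\item[(c)] $\displaystyle\limsup_{x\to\infty}|Rm|/R\le\sqrt3$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (b) replaces $(1-a)^{-2}$ by $(1-a)^{-1/2}$ in \eqref{CLest}. The exponent $k/2$ is
optimal for every $k$; see Section 6. We do not know whether the constant in (a) can be taken
universal on all of $M$.
\end{remark}

To make the constants independent of the soliton, we prove a quantitative form of Hamilton's
volume theorem. It leads to a compactness statement in which only $R$ is assumed bounded
(compare \cite{Der17}).

\begin{theorem}\label{vol}
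For each $\Lambda>0$ there is $v>0$ such that every $4$-dimensional expander with $Rc\ge0$
and $R\le\Lambda$ satisfies $\Vol B(x,\rho)\ge v\rho^4$ for all $x$ and $\rho$. Pointed at
the maximum of $f$, these expanders form a compact set in the smooth Cheeger-Gromov topology.
\end{theorem}

The constant $\sqrt3$ and the restriction on the dimension are both sharp. Below, $r$ is the
distance from a fixed point.

\begin{theorem}\label{ex}
{\rm(a)} For every $\varepsilon>0$ there is a $4$-dimensional expander with $Rc>0$ and
$\limsup_{x\to\infty}|Rm|/R>\sqrt3-\varepsilon$.

{\rm(b)} For every $n\ge5$ there is an asymptotically conical expander on $\RR^n$ with $Rc>0$
such that $R\le Cr^{-4}$ and $|Rm|\ge cr^{-2}$ along a curve going to infinity, with $c>0$.
In particular, $|Rm|/R^a$ is unbounded for every $a>1/2$.
\end{theorem}

Finally, Cao and Liu \cite[Theorem 1.4]{CL} bounded $|Rm|$ and $|\na Rm|$ by
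$C_\alpha R^\alpha$, for $\alpha<1/2$, with no sign condition on $Rc$. We obtain the endpoint.

\begin{theorem}\label{end}
Let $(M^4,g,f)$ be a complete noncompact gradient expanding Ricci soliton with $R$ positive
and bounded, and with $f\to-\infty$ at infinity. Then for each $k\ge0$ there is $C_k$ such
that $|\na^kRm|\le C_kR^{1/2}$ on $M$. For $k=0$, the exponent $1/2$ cannot be increased.
\end{theorem}

As in \cite{Chan,CL}, we start from an inequality of Munteanu and Wang that bounds $|Rm|$ by
$|Rc|+|\na Rc|/|\na f|$. Far out, $R$ is comparable to a constant on balls of radius
$1/|\na f|$. A linear estimate at that scale gives $|\na Rc|\le C|\na f|R$, which is exactly
what the inequality needs. Near the critical point of $f$ one must also exclude Ricci-flat
bubbles. For this we show that a distant level set of $f$ has positive Bakry-\'Emery Ricci
curvature, and apply the injectivity radius estimate of Petrunin and Tuschmann \cite{PT}.

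Section 2 contains background material. Theorems \ref{main} and \ref{vol} are proved in
Section 3, and the estimate of Theorem \ref{end} in Section 4. The examples are constructed in
Section 5. Section 6 gives an extension and an open question.

\section{Preliminaries}

We write $u=-f$, $X=\na u$ and $\Delta_f=\Delta+\na_X$. The following identities are
standard; see \cite{Ha95} and \cite[Section 2]{CL}.

\begin{lemma}
On any expander,
\begin{gather}
\na^2u=Rc+\tfrac12g,\qquad R+|X|^2=u,\qquad \na R=-2Rc(X),\label{id1}\\
R_{ijkl}X_l=\na_iR_{jk}-\na_jR_{ik},\label{id2}\\
\Delta_fR=-R-2|Rc|^2,\qquad \Delta_fR_{ik}=-R_{ik}-2R_{ijkl}R_{jl}.\label{id3}
\end{gather}
\end{lemma}

The field $X$ is complete \cite{Zhang}. Let $\varphi_\tau$ be its flow. Then
$g(t)=t\,\varphi_{-\ln t}^*g$ is a Ricci flow with $g(1)=g$, and
\begin{equation}\label{flow}
|T|_{g(t)}(y)=t^{-1}|T|_g(\varphi_{-\ln t}(y))\qquad\text{for } T=Rm,\ Rc,\ R.
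\end{equation}

If $Rc\ge0$, then $\na^2u\ge\frac12g$ and $X(R)\le 0$. This gives the following well-known
facts (compare \cite[Lemmas 2.2 and 2.3]{CL}).

\begin{lemma}\label{basic}
Suppose $Rc\ge0$. Then $u$ has a unique critical point $x_0$, and its other level sets are
spheres. The function $R$ is nonincreasing along $\varphi_\tau$, and $R_0=R(x_0)$. With
$r=d(x_0,\cdot)$,
\[ |X|\ge r/2,\qquad r^2/4\le u\le(\sqrt{R_0}+r/2)^2 . \]
Unless the expander is Gaussian, $R>0$ and $|\na\ln R|\le2|X|$.
\end{lemma}

We need a version of Shi's estimates that is linear in the tensor being differentiated.

\begin{lemma}\label{shi}
Let $g(t)$, $1-\rho^2\le t\le1$, be a complete Ricci flow with $|Rm|\le\rho^{-2}$ on
$\mathcal P=B_{g(1)}(x,\rho)\times[1-\rho^2,1]$. Then, for $T=Rc$ and for $T=Rm$,
\[ |\na^kT|(x,1)\le C(n,k)\,\rho^{-k}\sup_{\mathcal P}|T| . \]
\end{lemma}

\begin{proof}
Rescale so that $\rho=1$. Shi's local estimates \cite{Shi,Ha95} bound all derivatives of the
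curvature on a smaller parabolic neighborhood. Pull the flow back by the exponential map of
$g(1)$ to a ball of fixed radius in $T_xM$. There $\partial_tT=\Delta T+Rm*T$ is a linear,
uniformly parabolic system for $T$. Its principal part is diagonal and its coefficients are
bounded in every $C^j$. The interior Schauder estimates give the result.
\end{proof}

We shall also use three theorems from the literature.

\begin{proposition}[Munteanu-Wang \cite{MW}]\label{MWineq}
There is a universal $A_0$ such that, on a $4$-dimensional gradient Ricci soliton,
$|Rm|\le A_0\big(|Rc|+|\na Rc|/|\na f|\big)$ wherever $\na f\ne0$.
\end{proposition}

\begin{proposition}[Petrunin-Tuschmann \cite{PT}]\label{PTthm}
A closed simply connected $m$-manifold with finite $\pi_2$, with $Rc\ge\delta>0$ and with
sectional curvature at most $1$, has injectivity radius at least $i_0(m,\delta)>0$.
\end{proposition}

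\begin{proposition}[Cheeger-Naber \cite{CN}, Bando-Kasue-Nakajima \cite{BKN}]\label{ALE}
A complete Ricci-flat $4$-manifold with Euclidean volume growth is asymptotic to
$\RR^4/\Gamma$, for a finite group $\Gamma\subset O(4)$ acting freely on $\Sph^3$.
\end{proposition}

\section{The proof of the main results}

We begin with a pointwise inequality, which needs only a local hypothesis.

\begin{proposition}\label{point}
Let $(M^4,g,f)$ be an expander and let $\kappa\ge1$. Suppose $R>0$ and $|Rc|\le\kappa R$ on
$B(x,1)$. Then
\[ |X|^2\,|Rm|\le C(\kappa)\,(1+u)\,R\quad\text{at } x. \]
\end{proposition}

\begin{proof}
Constants in this proof depend only on $\kappa$. Put $a=|X|(x)$ and $\mu=\sqrt{1+u(x)}$. We
may assume $a>0$. Note that $a\le\mu$ and $R(x)\le\mu^2$. On $B(x,1/\mu)$ we have
$|\na\sqrt{1+u}|\le\frac12$, so \eqref{id1} gives
\[ |X|\le\tfrac32\mu,\qquad \|\na^2u\|_{\rm op}\le3\kappa\mu^2,\qquad
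|\na\ln R|\le3\kappa\mu . \]
Let $\sigma=a/(6\kappa\mu^2)\le1/(6\kappa\mu)$. It follows that
\begin{equation}\label{ball}
\frac a2\le|X|\le\frac1{4\sigma}\quad\text{and}\quad R\le2R(x)\qquad\text{on } B(x,\sigma).
\end{equation}

Suppose that $\rho\le\sigma$, that $B(y,\rho)\subset B(x,\sigma)$, and that
$|Rm|\le\rho^{-2}$ on $B(y,\rho)$. By \eqref{ball}, an integral curve of $X$ that starts in
$B(y,\rho/2)$ stays in $B(y,\rho)$ for time $\rho^2$. By \eqref{flow}, the Ricci flow
therefore satisfies $|Rm|\le2\rho^{-2}$ and $|Rc|\le4\kappa R(x)$ on
$B(y,\rho/2)\times[1-\rho^2/4,1]$. Lemma \ref{shi} gives $|\na Rc|(y)\le CR(x)/\rho$. By
Proposition \ref{MWineq},
\begin{equation}\label{key}
|Rm|(y)\le CR(x)\Big(1+\frac1{a\rho}\Big).
\end{equation}

Now set $d(z)=\sigma-\operatorname{dist}(x,z)$. Let $y$ maximize $d^2|Rm|$ on the closure of
$B(x,\sigma)$, and put $Q=|Rm|(y)$. If $d(y)^2Q>1$, take $\rho=\frac12Q^{-1/2}<d(y)/2$. On
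$B(y,\rho)$ we have $|Rm|\le4Q=\rho^{-2}$, so \eqref{key} applies. Since
$R(x)\le\sigma^{-2}$ and $R(x)/a\le\sigma^{-1}$, we get
\[ Q\le C(\sigma^{-2}+\sigma^{-1}Q^{1/2}), \]
and hence $Q\le C\sigma^{-2}$. In either case $d(y)^2Q\le C$, so $|Rm|\le C\sigma^{-2}$ on
$B(x,\sigma/2)$. We can now use \eqref{key} with $y=x$ and $\rho=c\sigma$. This gives
$|Rm|(x)\le CR(x)\mu^2/a^2$.
\end{proof}

For the rest of this section, $(M^4,g,f)$ is a non-flat expander with $Rc\ge0$ and
$R_0\le\Lambda$. Constants may depend on $\Lambda$ unless they are called universal. Since
$|Rc|\le R$, Proposition \ref{point} and Lemma \ref{basic} give a universal $C_0$ with
\begin{equation}\label{away}
|Rm|\le C_0R\,\frac{1+u}{|X|^2}=C_0R\Big(1+\frac{1+R}{|X|^2}\Big)
\le C_0R\Big(1+\frac{4(1+\Lambda)}{r^2}\Big).
\end{equation}
If $u\ge2R_0+1$, then $|X|^2\ge u-R_0\ge(1+u)/2$. Thus
\begin{equation}\label{univ}
|Rm|\le2C_0R\qquad\text{on }\{u\ge2R_0+1\}.
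\end{equation}

Next we prove the volume bound in Theorem \ref{vol}.

\begin{proposition}\label{noncol}
There is $v=v(\Lambda)>0$ such that $\Vol B(x,\rho)\ge v\rho^4$ for all $x$ and $\rho$.
\end{proposition}

\begin{proof}
Let $\Sigma=\{u=s\}$, where $s$ is large and will be fixed in terms of $\Lambda$. The set
$\{u\ge2\Lambda+1\}$ is preserved by $\varphi_\tau$ for $\tau\ge0$, and it contains the
$2$-neighborhood of $\Sigma$. By \eqref{flow}, \eqref{univ} and Lemma \ref{shi}, we have
$|\na^kRm|\le C_k$ within distance $1$ of $\Sigma$, with $C_k$ independent of $s$.

On $\Sigma$ put $N=|X|^{-1}$, so that $N^2=s^{-1}+O(s^{-2})$. The second fundamental form
$A=N\na^2u|_{T\Sigma}$ has eigenvalues between $N/2$ and $CN$. Hence
$(\tr A)A-A^2\ge\frac12N^2g$. For any function $u$ with gradient $X$,
\[ \tfrac12\na^2|X|^2=\na_X\na^2u+(\na^2u)^2+Rm(\cdot,X,\cdot,X). \]
Substituting \eqref{id1} gives
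\[ -Rm(\cdot,X,\cdot,X)=\na_XRc+Rc^2+\tfrac12Rc+\tfrac12\na^2R
\ \ge\ \na_XRc+\tfrac12\na^2R . \]
So, for a unit vector $e$ tangent to $\Sigma$, the Gauss equation yields
\begin{equation}\label{gauss}
Rc^\Sigma(e,e)\ge\big(Rc+N^2\na_XRc\big)(e,e)+\tfrac12N^2\na^2R(e,e)+\tfrac12N^2 .
\end{equation}

The first term on the right is almost nonnegative. To see this, note that by \eqref{id3} the
tensor $T=\na_XRc=-\Delta Rc-Rc+Rm*Rc$ satisfies $|\na T|\le C$ near $\Sigma$. Parallel
translate $e$ along the integral curve of $X$, and put $p(\tau)=Rc(e,e)\ge0$. For
$0\le\tau\le N^2$ the curve stays within distance $1$ of $\Sigma$, and
$|p''|=|\na_XT(e,e)|\le C\sqrt s$. Therefore
\[ 0\le p(N^2)\le\big(Rc+N^2\na_XRc\big)(e,e)+Cs^{-3/2}. \]
Also, $\na^2R|_{T\Sigma}$ differs from the intrinsic Hessian $\na_\Sigma^2R$ by
$O(s^{-1/2})$. So \eqref{gauss} becomes
\begin{equation}\label{BE}
Rc^\Sigma-\frac1{2s}\na^2_\Sigma R\ge\Big(\frac1{2s}-Cs^{-3/2}\Big)g|_\Sigma .
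\end{equation}

We turn \eqref{BE} into a Ricci bound by the usual warped product device (see \cite{Lott}).
Give $\Sigma\times\Sph^3$ the metric $g|_\Sigma+\psi^2g_{\Sph^3}$, where $\psi=e^{R/(6s)}$.
On $T\Sigma$ its Ricci tensor is
\[ Rc^\Sigma-3\psi^{-1}\na^2_\Sigma\psi=Rc^\Sigma-\tfrac1{2s}\na_\Sigma^2R+O(s^{-2}). \]
On unit vectors tangent to $\Sph^3$ it equals $2+O(s^{-1})$, and the mixed terms vanish. Fix
$s=s(\Lambda)$ so large that this metric has Ricci curvature at least $1/(4s)$. Its sectional
curvatures are at most $C$. The manifold is $\Sph^3\times\Sph^3$, which is $2$-connected.
Proposition \ref{PTthm} bounds its injectivity radius, and hence its volume, from below.
Thus $\Vol(\Sigma)\ge c(\Lambda)>0$.

Let $V(s')=\Vol\{u\le s'\}$. Since $\Delta u=R+2$, we have
$(\Lambda+2)V(s)\ge\int_\Sigma|X|\ge c$. Moreover, as in \cite{CarNi}, for $s'\ge s$,
\[ 2V(s')\le\int_{\{u=s'\}}|X|\le s'\int_{\{u=s'\}}|X|^{-1}=s'V'(s'). \]
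So $V(s')/s'^2$ is nondecreasing. As $\{u\le s'\}$ lies within distance $2\sqrt{s'}$ of
$x_0$, the asymptotic volume ratio is at least $c(\Lambda)$. The Bishop-Gromov inequality
finishes the proof.
\end{proof}

\begin{proposition}\label{sup}
We have $\sup_M|Rm|\le CR_0$, with $C=C(\Lambda)$.
\end{proposition}

\begin{proof}
By \eqref{away}, $Q=\sup_M|Rm|$ is finite. We first show that $Q\le C(\Lambda)$. If not,
there is a sequence of such expanders with $Q_i\to\infty$. By \eqref{away}, $Q_i$ is attained
within distance $CQ_i^{-1/2}$ of $x_0$. Lemma \ref{shi} gives
\[ |\na^kRm|\le C_kQ_i^{1+k/2},\qquad |\na^kRc|\le C_kQ_i^{k/2}. \]
By Proposition \ref{noncol}, a subsequence of the metrics $g_i=Q_ig$, pointed at $x_0$,
converges smoothly. The limit $(M_\infty,g_\infty)$ is complete, Ricci-flat and not flat, and
it has Euclidean volume growth.

The functions $u_i=Q_i(u-u(x_0))$ vanish to first order at $x_0$. Their Hessians
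$\frac12g_i+Q_iRc$ are bounded with all derivatives with respect to $g_i$. So they
subconverge to a function $u_\infty$ with $\na^2u_\infty\ge\frac12g_\infty$, and $M_\infty$
is diffeomorphic to $\RR^4$. In particular $M_\infty$ is simply connected at infinity, and
the group $\Gamma$ of Proposition \ref{ALE} is trivial. By the equality case of the
Bishop-Gromov inequality, $M_\infty$ is flat. This is a contradiction.

Since $Q\le C(\Lambda)$, Lemma \ref{shi} at a fixed scale gives $|\na Rm|\le CQ$ and
$|\na^2Rc|\le CR_0$. Differentiating \eqref{id2},
\[ R_{ijkl}\na_p\na_lu=\na_p(\na_iR_{jk}-\na_jR_{ik})-X_l\na_pR_{ijkl}. \]
As $\na^2u\ge\frac12g$, it follows that $|Rm|\le CR_0+C_1|X|Q$. Where $|X|\le1/(2C_1)$, this
gives $|Rm|\le CR_0+Q/2$. Elsewhere, \eqref{away} gives $|Rm|\le CR_0$. Hence $Q\le 2CR_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
On $B(x_0,1)$, Lemma \ref{basic} gives $|\na\ln R|\le C$, so $R\ge cR_0$ there, and
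Proposition \ref{sup} applies. Outside $B(x_0,1)$ we use \eqref{away}. The last assertion is
\eqref{univ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vol}]
The volume bound is Proposition \ref{noncol}. Proposition \ref{sup} and Lemma \ref{shi} bound
every $|\na^kRm|$ in terms of $\Lambda$. Since $u(x_0)\le\Lambda$ and $X(x_0)=0$, equation
\eqref{id1} gives local bounds for all derivatives of $u$. So any sequence subconverges, and
the defining conditions pass to the limit.
\end{proof}

For part (b) we need the following analogue of Hamilton's gradient estimate for bounded
solutions of the heat equation \cite{Ha93}.

\begin{lemma}\label{grad}
Let $\ell=1+\ln(R_0/R)$. Then $|\na\ln R|^2\le C\ell$.
\end{lemma}

\begin{proof}
Put $w=\ln R$, $\theta=2|Rc|^2/R$ and $\mathcal D=\Delta_f+2\na w\cdot\na$. Then
$0\le\theta\le2\Lambda$. Since $|\na Rc|\le C$, we also have $|\na\theta|\le C(1+|\na w|)$.
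By \eqref{id3}, $\Delta_fw=-|\na w|^2-1-\theta$. The weighted Bochner formula and \eqref{sol}
give
\[ \mathcal D|\na w|^2\ge-|\na w|^2-2\langle\na w,\na\theta\rangle\ge-C_2(1+|\na w|^2),
\qquad \mathcal Dw\ge|\na w|^2-1-2\Lambda . \]
Since $X(w)\le0$, we have $\mathcal Du\le u+2$, and so $\mathcal Du^2\le2u^2+6u\le5u^2+3$.
For $0<\eta<1$ consider
\[ \Phi=|\na w|^2-(C_2+6)\ln(R_0/R)-\eta u^2 . \]
As $|\na w|^2\le4u$, the function $\Phi$ attains its maximum. If the maximum is positive,
then $\eta u^2\le|\na w|^2$ at that point, and there
$0\ge\mathcal D\Phi\ge|\na w|^2-C$. Thus $\Phi\le C$ on $M$. Now let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $\rho=c\,\ell(x)^{-1/2}$ with $c=c(\Lambda)$ small. By Lemma \ref{grad}, $\sqrt\ell$ is
$C$-Lipschitz. So $\ell\ge\ell(x)-C$, that is, $R\le CR(x)$, on $B(x,\rho)$. The function $R$
is nonincreasing along $\varphi_\tau$. Hence part (a) and \eqref{flow} give
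$|Rm|\le CR(x)\le\rho^{-2}$ on $B(x,\rho)\times[1-\rho^2,1]$. By Lemma \ref{shi},
$|\na^kRm|(x)\le C_k\rho^{-k}R(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Take $x_i\to\infty$, and put $\lambda_i=|X|(x_i)\to\infty$ and $g_i=\lambda_i^2g$. By Theorem
\ref{vol}, $(M,g_i,x_i)$ subconverges to flat $\RR^4$, and $\na^{g_i}u$ converges to a
constant unit vector $e_0$. By Lemma \ref{basic}, on any $g_i$-ball of fixed radius about
$x_i$ we have $R\le CR(x_i)$ and $\ell\le C\lambda_i^2$. So, by (a) and (b), the tensors
$\lambda_i^4Rm_g/R(x_i)$ subconverge smoothly to a field $T$ of algebraic curvature tensors
on $\RR^4$. We must show that $|T(0)|\le\sqrt3$.

Let $S\ge0$ be the Ricci contraction of $T$, so that $\tr S(0)=1$. Equations
\eqref{id1}--\eqref{id3} and the Bianchi identity become
\begin{equation}\label{lim}
\Delta S+\partial_0S=0,\quad 2\operatorname{div}S=d\tr S=-2Se_0,\quad
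T_{ijk0}=\partial_iS_{jk}-\partial_jS_{ik}.
\end{equation}
Every nonnegative solution of $\Delta\psi=\frac14\psi$ on $\RR^4$ has the form
$\int_{\Sph^3}e^{\omega\cdot x/2}d\nu(\omega)$ for a finite measure $\nu$ \cite{CaLi}. Apply
this to $e^{x\cdot e_0/2}S(v,v)$ for constant vectors $v$. A compactly supported signed
measure is determined by its Laplace transform, so we can polarize to obtain
\[ S(x)=\int e^{\xi\cdot x}\,\mathsf S(\xi)\,d\nu(\xi),\qquad
\mathsf S\ge0,\quad\tr\mathsf S=1 . \]
Here $\nu$ is a probability measure on the sphere $\{|\xi|^2+\xi_0=0\}$. By the same
uniqueness, \eqref{lim} gives $\mathsf S\xi=\xi/2$ and $\mathsf Se_0=-\xi/2$ for $\nu$-almost
every $\xi$.

For each such $\xi$ we find an algebraic curvature tensor $\mathsf T(\xi)$ with Ricci
contraction $\mathsf S$ and with
\begin{equation}\label{mode}
\mathsf T_{ijk0}=\xi_i\mathsf S_{jk}-\xi_j\mathsf S_{ik},\qquad |\mathsf T|\le\sqrt3 .
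\end{equation}
If $\xi=0$, then $\mathsf Se_0=0$. Take the curvature tensor on the $3$-space $e_0^\perp$
with Ricci contraction $\mathsf S$. It has $|\mathsf T|^2=4|\mathsf S|^2-1\le3$.

If $\xi\ne0$, put $\zeta=\xi/|\xi|$ and $\mathsf S'=\mathsf S-\frac12\zeta\otimes\zeta$. Then
$\mathsf S'\ge0$, $\tr\mathsf S'=\frac12$ and $\mathsf S'\zeta=0$. Since $\zeta_0=-|\xi|$, we
also have $\mathsf S'e_0=0$. The tensor
\[ \mathsf T_{ijkl}=\mathsf S'_{ik}\zeta_j\zeta_l+\mathsf S'_{jl}\zeta_i\zeta_k
-\mathsf S'_{il}\zeta_j\zeta_k-\mathsf S'_{jk}\zeta_i\zeta_l \]
has Ricci contraction $\mathsf S$ and satisfies \eqref{mode}, with
$|\mathsf T|=2|\mathsf S'|\le1$.

The difference $T(0)-\int\mathsf T\,d\nu$ has zero Ricci contraction, and it vanishes when
one argument is $e_0$. It is thus a Ricci-flat curvature tensor in dimension three, and so it
is zero. Hence $|T(0)|\le\sqrt3$.
\end{proof}

\section{The endpoint estimate for 4D expanders with $R>0$ and proper $f$}

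Here we prove the estimate in Theorem \ref{end}; its sharpness is shown in Section 5. The
bound $|Rc|^2\le CR$ is already in \cite[Proposition 4.1]{CL}. What we add is the same bound
for $\na Rc$.

\begin{proof}[Proof of the estimate in Theorem \ref{end}]
By Chan's theorem \cite{Chan}, $Rm$ is bounded. So, for $\frac12\le t\le1$, the Ricci flow
$g(t)$ has bounded curvature and bounded curvature derivatives. Write
$\Box=\partial_t-\Delta$ and $\tau=t-\frac12$. Then $\Box R=2|Rc|^2$, and for $T=Rc$ or
$T=Rm$,
\begin{equation}\label{bern}
\Box|\na^jT|^2\le-2|\na^{j+1}T|^2+C_j\sum_{i\le j}|\na^iT|^2 .
\end{equation}
For large $L$, the function $\Psi=\tau^2|\na Rc|^2+L\tau|Rc|^2$ therefore satisfies
$\Box\Psi\le C|Rc|^2$. So $\Psi-CR$ is a bounded subsolution of the heat equation, and it is
negative at $\tau=0$. The maximum principle gives $|Rc|^2+|\na Rc|^2\le CR$ at $t=1$. Since
$|X|^2=u-R\to\infty$, Proposition \ref{MWineq} gives $|Rm|^2\le CR$ outside a compact set. As
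$R>0$, this holds on all of $M$.

For $k\ge1$, put $\Psi_k=\sum_{j=0}^kL_j\tau^j|\na^jRm|^2$ with $L_0\gg\dots\gg L_k=1$. By
\eqref{bern}, $\Box\Psi_k\le C|Rm|^2\le C\Psi_k$. By \eqref{flow} and the case $k=0$, we have
$\Psi_k\le C'R$ at $\tau=0$. Since $\Box R\ge0$, the maximum principle gives
$e^{-C\tau}\Psi_k\le C'R$ up to $t=1$.
\end{proof}

\section{Examples}

The examples are perturbations of the Gaussian expander. They are obtained by running the
Ricci-DeTurck flow from a cone close to $\RR^n$, a method that goes back to \cite{KL,DL}. The
main issue is to verify that $Rc>0$.

Let $n=m+1\ge4$. Let $\gamma_\delta$, $0\le\delta\le\delta_0$, be a smooth family of metrics
on $\Sph^m$, with $\gamma_0$ the standard metric. Define a smooth family $E_\delta$ by
\[ Rc(\gamma_\delta)-(m-1)\gamma_\delta=\delta E_\delta . \]
The cone metric $c_\delta=d|x|^2+|x|^2\gamma_\delta$ on $\RR^n\setminus\{0\}$ has Ricci
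tensor $\delta E_\delta$. Let $g_E$ be the Euclidean metric. The Ricci-DeTurck flow is
\[ \partial_tg=-2Rc+\mathcal L_Wg,\qquad W^k=g^{ij}\Gamma_{ij}^k . \]

We use the following theorem of Koch and Lamm \cite[Theorem 4.3]{KL}. If
$\varepsilon=\|g_0-g_E\|_{L^\infty}$ is small, the flow has a global solution with initial
value $g_0$, and $|(t\partial_t)^l(\sqrt t\,\partial_x)^j(g-g_E)|\le C_{j,l}\,\varepsilon$.
The solution is unique in a small ball of a scale-invariant Banach space contained in
$L^\infty$, and it depends analytically on $g_0$.

\begin{lemma}\label{exist}
For small $\delta$, let $g(t)$ be this solution with $g_0=c_\delta$.
\begin{itemize}
\item[(i)] We have $g_{ij}(x,t)=g_{ij}(x/\sqrt t,1)$. Away from $x=0$, the solution is smooth
up to $t=0$, and
$|\partial_t^l\partial_x^j(g-g_E)|\le C_{j,l}\,\delta\,(|x|+\sqrt t)^{-j-2l}$.
\item[(ii)] The metric $g(1)$ is a complete gradient expander, with $X=x/2+W$.
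\item[(iii)] If $E_0>0$ almost everywhere, then on any given compact set $Rc(g(1))>0$ for all
sufficiently small $\delta>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Self-similarity follows from uniqueness. Put $h=g-g_E$. Then
$x\cdot\partial_xh=-2t\partial_th$, so $(x\cdot\partial_x)^jh=O(\delta)$ for every $j$. The
map $SO(n)\to L^\infty$, $\mathcal O\mapsto\mathcal O^*c_\delta-g_E$, is $O(\delta)$ in every
$C^j$. The solution map is analytic and commutes with rotations, so all angular derivatives
of $h$ are also $O(\delta)$, uniformly in $t$. Interior estimates for the elliptic operators
$(x\cdot\partial_x)^{2j}+\Delta_{\Sph^m}^j$ on the cylinder then bound the mixed derivatives.
Thus $|\partial_x^jh|\le C_j\delta|x|^{-j}$. Combine this with the Koch-Lamm bounds, and use
the equation $\partial_th=g^{ab}\partial_a\partial_bh+\partial h*\partial h$ for the time
derivatives.

(ii) At $t=1$, self-similarity gives $\partial_tg=g-\mathcal L_{x/2}g$. Hence
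$\mathcal L_Xg=2Rc+g$, and it remains to show that $\omega=dX^\flat$ vanishes. The Bianchi
identity gives $\Delta X+Rc(X)=0$. In terms of the Hodge Laplacian $\Delta_H=-(dd^*+d^*d)$,
\[ \Delta_HX^\flat=-2Rc(X,\cdot)=X^\flat-\mathcal L_XX^\flat . \]
Apply $d$, and use $\na_iX_j=R_{ij}+\frac12g_{ij}+\frac12\omega_{ij}$. The terms quadratic in
$\omega$ cancel, leaving
\[ \Delta\omega+\na_X\omega=Rm*\omega,\qquad |Rm|\le C\delta . \]
Since $c_\delta(x/2,\cdot)$ is exact, (i) gives $\omega=O(|x|^{-2})$. For small $\delta$, the
function $\phi=(1+|x|^2)^{-1/2}$ satisfies $\Delta\phi+X(\phi)\le-c\phi$, with $c>0$
independent of $\delta$. So $|\omega|/\phi$ tends to zero at infinity and has no positive
maximum. Thus $\omega=0$.

(iii) The derivative of the solution map at $g_E$ is the Euclidean heat semigroup
$e^{t\Delta}$, which commutes with the linearized Ricci operator. Since $n>2$, the linearized
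Ricci tensor of $\partial_\delta c_\delta|_{\delta=0}$ is, as a distribution, the locally
integrable tensor $E_0$. Hence $\delta^{-1}Rc(g(1))\to e^{\Delta}E_0$ locally uniformly. At
almost every point, $E_0\ge0$ and its kernel is the radial line. So $e^\Delta E_0$ is
positive definite everywhere.
\end{proof}

For $y\in\RR^m$ define
\[ P(y)=m|y|^2I+(m-2)\,y\otimes y,\qquad b=m^2+m-2 . \]
Then $\tr P=b|y|^2$ and $\Delta_yP=2bI$.

\begin{lemma}\label{pos}
There is $\eta=\eta(m)>0$ with the following property. Suppose $E_0>0$ outside a finite set,
possibly empty. Suppose that, in $\gamma_0$-normal coordinates $y$ at each point of this set,
$E_\delta=O(|y|^2)$ for all $\delta$, and the quadratic part of $E_0$ differs from $P$ by at
most $\eta|y|^2$. Then $Rc(g(1))>0$ on $\RR^n$ for all small $\delta>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{exist}(i) and (iii), it suffices to find $t_0>0$, independent of $\delta$, such
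that $Rc(g(t))>0$ on $\Sph^m\times(0,t_0]$. The field $Y=x/2+tW$ is transverse to $\Sph^m$.
By \eqref{id1} and self-similarity,
\[ Rc(Y,\cdot)=-\tfrac t2\,dR,\qquad \tfrac x2\cdot\partial_xR=-R-t\partial_tR . \]
So, for $e\in T\Sph^m$ and $\beta\in\RR$, the value of $Rc$ on $e+\beta t^{-1/2}Y$ is
\begin{equation}\label{form}
Rc(e,e)-\beta\sqrt t\,e(R)+\tfrac12\beta^2\big(R+t\partial_tR-tW(R)\big).
\end{equation}
Near $\Sph^m\times[0,1]$, the tensors $\delta^{-1}Rc$ are bounded in every $C^j$, uniformly
in $\delta$. Thus \eqref{form}, divided by $\delta$, equals
$E_\delta(e,e)+\frac12\beta^2\tr E_\delta+O(\sqrt t)(|e|^2+\beta^2)$. For small $t$ and
$\delta$, this is positive outside any fixed neighborhood of the finite set.

Let $p$ be a point of the finite set. The tensor $Rc(c_\delta)$ and its first derivatives
vanish along the ray through $p$. So at $(p,0)$ the evolution equation of $Rc$ reduces to
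$\partial_tRc=\Delta Rc$, which gives
\[ \delta^{-1}\partial_tRc|_{T\Sph^m}=2bI+O(\eta+\delta),\qquad
\delta^{-1}\partial_tR=2mb+O(\eta+\delta). \]
Put $\lambda=|y|^2+t$. By Taylor's formula, \eqref{form} divided by $\delta$ equals
\begin{multline*}
P(y)(e,e)+2bt|e|^2-2b\beta\sqrt t\,\langle y,e\rangle+\tfrac12\beta^2\big(b|y|^2+4mbt\big)\\
=P(y)(e,e)+2b\big|\sqrt t\,e-\tfrac12\beta y\big|^2+2mbt\beta^2,
\end{multline*}
up to an error of at most $\big(C(m)\eta+C\delta+C\sqrt\lambda\big)\lambda(|e|^2+\beta^2)$.
The displayed form in $(e,\beta)$ is positive definite whenever $(y,t)\neq(0,0)$. By
homogeneity it is at least $c(m)\lambda(|e|^2+\beta^2)$. This dominates the error when
$\eta$, $\delta$ and $\lambda$ are small.
\end{proof}

By self-similarity, for $p\in\Sph^m$ and $T=Rm$ or $R$,
\begin{equation}\label{ray}
\rho^2\,|T|_{g(1)}(\rho p)=|T|_{g(\rho^{-2})}(p)=|T|_{c_\delta}(p)+O(\rho^{-2})
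\qquad(\rho\to\infty).
\end{equation}
We shall also use a standard computation. Suppose the first derivatives of a metric vanish at
$y=0$, and $\mathcal A$ is an algebraic curvature tensor. Then adding
$-\frac13\mathcal A_{ikjl}y^ky^l\,dy^idy^j$ to the metric adds $\mathcal A$ to its curvature
tensor at $0$.

\begin{proof}[Proof of Theorem \ref{ex}]
(a) Let $m=3$, and let $B$ be a positive definite form on $T_p\Sph^3$. Let $\mathcal A$ be
the algebraic curvature tensor with Ricci contraction $B-2\gamma_0$. Given $\eta'>0$, choose
a cutoff function $0\le\chi\le1$ that equals $1$ near $p$, is supported in $\{|y|\le\eta'\}$,
and satisfies $|y||\partial\chi|+|y|^2|\partial^2\chi|\le\eta'$. A slowly varying function of
$\ln|y|$ will do. Put
\[ \gamma_\delta=(1-\delta)\gamma_0
-\tfrac\delta3\,\chi\,\mathcal A_{ikjl}y^ky^l\,dy^idy^j . \]
Then $E_0(p)=B$ and $E_0=2(1-\chi)\gamma_0+\chi B+O(\eta')$. This is positive for small
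$\eta'$, so Lemma \ref{pos} gives $Rc>0$. The curvature of the cone at $p$ is the
$3$-dimensional curvature tensor with Ricci contraction $\delta E_\delta$. By \eqref{ray},
along the ray through $p$,
\[ |Rm|^2/R^2\to4|E_\delta|^2/(\tr E_\delta)^2-1 , \]
the right side being evaluated at $p$. This is as close to $3$ as we like if $B$ is close to
a form of rank one and $\delta$ is small.

(b) Let $m\ge4$. Solve $w''=-w-2\delta w^3$ with $w(0)=0$ and $w'(0)=1$, and let $L_\delta$
be the first positive zero of $w$. Then $w$ is odd about $0$ and about $L_\delta$, and
$w'^2=1-w^2-\delta w^4$. So $d\vartheta^2+w^2g_{\Sph^{m-1}}$ is a smooth metric on the
sphere. Rescaling $[0,L_\delta]$ linearly to $[0,\pi]$, we obtain a smooth family
$\gamma^\circ_\delta$ on $\Sph^m$. Its radial and tangential sectional curvatures are
$1+2\delta w^2$ and $1+\delta w^2$. The corresponding $E_\delta$ has radial eigenvalue
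$2(m-1)w^2$ and tangential eigenvalue $mw^2$. It is positive except at the two poles, where
the quadratic part of $E_0$ is $P$.

Since $m\ge4$, there is a nonzero algebraic Weyl tensor $\mathcal W$ on $\RR^m$. With a fixed
radial cutoff function $\chi$ at the north pole $p$, put
\[ \gamma_\delta=\gamma^\circ_\delta
-\tfrac\delta3\,\chi\,\mathcal W_{ikjl}y^ky^l\,dy^idy^j . \]
At $p$ the metric is a multiple of the identity, and its curvature has changed by the
trace-free tensor $\delta\mathcal W$. So $E_\delta(p)=0$. The metric is even in $y$, and
therefore $E_\delta=O(|y|^2)$. The tensor $E_0$ has changed by $O(|\mathcal W||y|^2)$. If
$|\mathcal W|$ is small, Lemma \ref{pos} applies and gives $Rc>0$. At $p$ the cone has $R=0$
and $Rm=\delta\mathcal W\ne0$. The conclusion follows from \eqref{ray}.
\end{proof}

\begin{proof}[Sharpness in Theorem \ref{end}]
Let $\gamma_\delta$ be Berger metrics on $\Sph^3$, non-round for $\delta>0$ and scaled to
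have scalar curvature $6$. The cone is scalar-flat and nowhere flat. By Lemma \ref{exist} and
\eqref{ray}, the expander has proper potential, $|Rm|\ge cr^{-2}$ at infinity, and
$|R|\le C\delta(1+r)^{-4}$. It remains to check that $R>0$. For $\phi=(1+u)^{-3/2}$,
\[ (\Delta_f+1)\phi=(1+u)^{-7/2}\big(-\tfrac12u^2+\tfrac54u-2-\tfrac{15}4R\big)<0 \]
when $\delta$ is small. Also $(\Delta_f+1)R=-2|Rc|^2\le0$, and $R/\phi\to0$ at infinity. So
$R/\phi$ has no negative minimum, and $R\ge0$. Since $Rc\not\equiv0$, the strong maximum
principle gives $R>0$.
\end{proof}

\section{Further remarks}

\subsection{Beyond nonnegative Ricci curvature}
Proposition \ref{point} is local, so it has the following consequence.

\begin{theorem}
Let $(M^4,g,f)$ be an expander with $R$ positive and bounded, and with $f\to-\infty$ at
infinity. Then $|Rm|/R$ is bounded if and only if $|Rc|/R$ is bounded.
\end{theorem}

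\begin{proof}
If $|Rc|\le\kappa R$, apply Proposition \ref{point} outside a compact set, where
$(1+u)/|X|^2\le2$. On the compact set, use $R>0$. The converse is clear.
\end{proof}

As noted in \cite[Section 5.1]{CL}, the hypotheses on $R$ and $f$ hold if $R>0$ everywhere
and $Rc\ge0$ outside a compact set. So the decay assumption can also be dropped from
\cite[Theorem 5.1]{CL}.

\subsection{Optimality of the derivative estimates}
Take the product of a positively curved $2$-dimensional expander \cite{Cao97} with the
Gaussian expander on $\RR^2$. On the surface, $\na R=-RX$, so $R=R_0e^{R_0-u}$. Along a ray
from $x_0$ in the surface we have $u'=\sqrt{u-R}\to\infty$, while $u''=(1+R)/2$ is bounded
with all its derivatives. Hence
\[ |\partial_r^kR|=(1+o(1))\,R\,\big(\ln(R_0/R)\big)^{k/2}. \]
So the exponent in Theorem \ref{main}(b) cannot be lowered. In particular, the bound
$|\na\ln R|\le C$ considered in \cite[Question 3]{CL} fails, and Lemma \ref{grad} is its
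optimal replacement.

\subsection{An open question}
The constant in Theorem \ref{main}(a) depends on $\Lambda$ only on the compact set
$\{-f\le2R_0+1\}$. Our argument does not remove this dependence, because the lower bound
\eqref{BE} degenerates as $\Lambda\to\infty$.

\medskip
\noindent{\bf Question.} Is there a universal $C$ such that $|Rm|\le CR$ on every
$4$-dimensional expander with $Rc\ge0$? Can one take $C=\sqrt3$?

\medskip
By Theorem \ref{ex}(a), no smaller constant is possible.

\end{document}
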